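\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Deg}{Deg}
\newcommand{\ten}{\otimes}
\newcommand{\hd}{\mathbin{\nabla}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
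\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\Cg}{\mathscr{C}_{\mathfrak{g}}}
\newcommand{\ZZ}{\mathscr{Z}}
\newcommand{\univ}{\mathrm{univ}}
\newcommand{\ren}{\mathrm{ren}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\mc}{\mathcal}

\begin{document}

\title[Monoidal Calabi--Yau reduction]{Monoidal Calabi--Yau reduction and the rigidity of localized Hernandez--Leclerc categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a monoidal counterpart of Iyama--Yoshino reduction. Let $F$ be any real simple module over any quantum affine algebra. We prove that $F$ can be inverted in a natural category of modules commuting with it, and that the result is a rigid tensor category categorifying the localization of the Grothendieck ring at $F$. We deduce that the Hernandez--Leclerc categories $\CC_\ell$, and more generally the categories attached to positive braids by Kashiwara--Kim--Oh--Park, become rigid once their frozen modules are inverted. The new duality functor categorifies the suspension of the cluster category. In every affine type, it expresses the dimensions of all extension groups between reachable objects as pole orders of $R$-matrices. For $\CC_\ell$ in untwisted simply-laced type, it satisfies Zamolodchikov periodicity, up to frozen factors, on all simple modules.
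\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and outline}

Many cluster algebras of Lie-theoretic origin have both an additive and a monoidal categorification. Cluster monomials correspond to rigid objects of a $2$-Calabi--Yau triangulated category in the first, and to real simple objects of an abelian monoidal category in the second. A growing list of numerical invariants is known to match under this correspondence. In this paper we look for a monoidal counterpart of the triangulated structure itself, and more precisely of the suspension functor.

On the \emph{additive} side, the suspension $\Sigma$ of Amiot's cluster category \cite{Ami09} accounts for Donaldson--Thomas transformations \cite{Kel12} and enters Keller's proof of the periodicity conjecture \cite{Kel13}. It also behaves well when variables are frozen. By Iyama--Yoshino \cite{IY08}, the objects having no extension with a given rigid object $R$ form a new $2$-Calabi--Yau triangulated category once $R$ is factored out. Its suspension is obtained from the old one by a universal extension with $R$.

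On the \emph{monoidal} side, Hernandez--Leclerc \cite{HL10} introduced subcategories $\CC_\ell$ of the category $\Cg$ of finite-dimensional integrable modules over a quantum affine algebra $U_q'(\g)$. Kashiwara--Kim--Oh--Park \cite{KKOP20,KKOP24a,KKOP25} proved that they categorify cluster algebras. They did the same for a larger family of categories $\Cg^{\mathbb D}(\mathsf b)$, indexed by a complete duality datum $\mathbb D$ and a positive braid $\mathsf b$. Their main tools are the integers $\Lambda(V,W)$ and $\dd(V,W)$ extracted from $R$-matrices. For reachable modules, $\dd$ is the dimension of a first extension group by the work of Cao \cite{Cao23}. Canesin--Cao--Janssens \cite{CCJ26} then expressed $\Lambda$ through \emph{negative} extensions in the Higgs category $\mc H$ of Wu \cite{Wu23}. Their key identity is
\begin{equation}\label{eq:CCJ}
\dd(V,\DD^{-n}W)=\dim\Ext^{1-n}_{\mc H}(M,N)\qquad(n\geq 1),
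\end{equation}
where $\DD$ is the right duality functor of $\Cg$ and $M,N\in\mc H$ correspond to $V,W$. They prove it for the modules of the initial seed, when $\g$ is untwisted of simply-laced type and the data are adapted to a quiver.

Identity \eqref{eq:CCJ} supports the idea that duality corresponds to suspension; see also \cite{KK19,Qin21}. However, $\DD$ shifts spectral parameters, and so it preserves none of the categories $\CC_\ell$. These categories are not rigid, although their cluster categories are triangulated. For quiver Hecke algebras, a similar defect was repaired in \cite{KKOP21,KKOP23}, following a construction of Kang--Kashiwara--Kim in type $\mathsf A$ \cite{KKK18}: the category $\CC_w$ becomes rigid after its frozen modules are inverted. Those papers localize at graded braiders and use the structure of determinantial modules. Under quantum affine Schur--Weyl duality, $\CC_w$ corresponds to a reduced braid, whereas $\CC_\ell$ corresponds to a braid whose length grows with $\ell$.

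We show that, over a quantum affine algebra, \emph{every} real simple module can be inverted and the outcome is \emph{always} rigid. This statement involves no cluster algebra, and it is the monoidal form of the theorem of Iyama--Yoshino. It thereby adds to the monoidal analogues of cluster-tilting theory found by Sakamoto \cite{Sak26}. When we apply it to frozen modules, the new duality functor turns out to be the suspension.

\subsection{Reduction at a real simple module}

Let $\g$ be of arbitrary affine type and let $F\in\Cg$ be a real simple module. We write $F^n$ for $F^{\ten n}$, and $M\hd N$ for the head of $M\ten N$. For $d\in\Z$, let $\ZZ_F^d$ be the full subcategory of modules all of whose composition factors $L$ satisfy
\[
\dd(F,L)=0\qquad\text{and}\qquad\Lambda(L,F)=d.
\]
The \emph{commutant} $\ZZ_F$ is the full subcategory of $\Cg$ formed by the finite direct sums of objects of the categories $\ZZ_F^d$. The definition only refers to composition factors. Our first result says that $F$ nevertheless commutes with every object of $\ZZ_F$ and can be cancelled.

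\begin{maintheorem}[Theorem \ref{thm:commutant}]\label{main:commutant}
The endofunctors $F\ten-$ and $-\ten F$ of $\ZZ_F$ are fully faithful, and $F\ten X\cong X\ten F$ for every $X\in\ZZ_F$.
\end{maintheorem}

This is enough to adjoin an inverse of $F$ to $\ZZ_F$, without choosing a braiding. We denote the resulting monoidal category by $\Cg[F^{-1}]$. The following is the main result of the paper.

\begin{maintheorem}[Theorem \ref{thm:rigid}]\label{main:rigid}
For every real simple module $F$, the category $\Cg[F^{-1}]$ is a rigid abelian monoidal length category whose Grothendieck ring is $K_0(\Cg)[[F]^{-1}]$. The right and left duals of a simple module $L\in\ZZ_F$ are
\[
\DD_FL\cong(F^n\hd\DD L)\ten F^{-n}\qquad\text{and}\qquad\DD_F^{-1}L\cong F^{-n}\ten(\DD^{-1}L\hd F^n)
\]
for all sufficiently large $n$.
\end{maintheorem}

We do not assume that $F$ is a cluster monomial or that $L$ is real. The functor $\DD_F$ preserves the $\Lambda$-invariant of every pair of simple objects (Proposition \ref{prop:Lambda}).

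\subsection{Monoidal categorification of the suspension}

Let $\CC=\Cg^{\mathbb D}(\mathsf b)$ and let $F$ be the tensor product of its frozen modules. Let $\mc C$ be the cluster category of the unfrozen part of its initial quiver, endowed with a non-degenerate potential. For a reachable rigid object $X\in\mc C$, denote by $V(X)\in\CC$ the corresponding cluster monomial without frozen factors. Write $L\sim L'$ if $L$ and $L'$ differ by a tensor product of frozen modules and their inverses.

\begin{maintheorem}[Theorem \ref{thm:braids}]\label{main:braids}
Let $\g$, $\mathbb D$ and $\mathsf b$ be arbitrary. The category $\CC$ is a full monoidal subcategory of its localization $\CC[F^{-1}]$, and $\CC[F^{-1}]$ is rigid. For reachable rigid objects $X,Y\in\mc C$ and all $n\in\Z$, we have
\[
\DD_F^nV(X)\sim V(\Sigma^nX)\qquad\text{and}\qquad\dd(V(X),\DD_F^nV(Y))=\dim\Hom_{\mc C}(X,\Sigma^{n+1}Y).
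\]
\end{maintheorem}

For $n\geq0$, the spaces on the right are the \emph{positive} extension groups of a Higgs category with stable category $\mc C$. Thus Theorem \ref{main:braids} supplies the degrees missing from \eqref{eq:CCJ}. The same holds after any further cluster variables are inverted, with $\mc C$ replaced by the corresponding Iyama--Yoshino reduction (Theorem \ref{thm:suspension}).

Since $\DD_F^2$ is an exact monoidal autoequivalence, it acts on imaginary simple modules as well as on real ones, and it preserves the submodule lattices of their tensor products. For the original categories of Hernandez--Leclerc, its action on simple objects has finite order up to frozen factors.

\begin{maintheorem}[Theorem \ref{thm:periodicity}]\label{main:periodicity}
Let $\g$ be untwisted of simply-laced type, and let $h$ be the Coxeter number of the corresponding finite Dynkin diagram. Put $N=(h+\ell+1)/\gcd(h,\ell+1)$. Then $\DD_F^{2N}L\sim L$ for every simple module $L\in\CC_\ell$.
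\end{maintheorem}

Theorem \ref{main:periodicity} concerns isomorphism classes of simple objects; we do not prove an isomorphism of functors. Our results also leave open the conjecture of \cite{HL10} that every real simple module is a cluster monomial. For this reason, the comparison with $\Sigma$ in Theorem \ref{main:braids} is stated for reachable objects only.

\subsection{Organization}

Section \ref{sec:background} collects the facts on $R$-matrices that we use. We study the commutant and prove Theorem \ref{main:commutant} in Section \ref{sec:commutant}. In Section \ref{sec:localization}, we construct the localization and prove Theorem \ref{main:rigid}. Cluster algebras first appear in Section \ref{sec:suspension}, where we compare duality and suspension for any monoidal categorification in $\Cg$ with a reddening sequence. Theorems \ref{main:braids} and \ref{main:periodicity} are deduced in Section \ref{sec:braids}.

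\section{Background on quantum affine algebras}\label{sec:background}

We follow the conventions of \cite{KKOP20}. The base field $\kk$ is the algebraic closure of $\mathbb C(q)$, and $\one$ is the trivial module.

\subsection{Duality and \texorpdfstring{$R$}{R}-matrices}

The category $\Cg$ is a rigid abelian monoidal length category with commutative Grothendieck ring. The right dual of $M$ comes with morphisms $\ev\colon M\ten\DD M\to\one$ and $\coev\colon\one\to\DD M\ten M$. We have adjunctions
\begin{equation}\label{eq:adjunction}
\begin{split}
\Hom(M\ten X,Y)&\cong\Hom(X,\DD M\ten Y),\\
\Hom(X\ten\DD M,Y)&\cong\Hom(X,Y\ten M).
\end{split}
\end{equation}
Let $M_z=\kk[z^{\pm1}]\ten M$ be the affinization of $M$, and let $M_a$ be its fiber at $a\in\kk^\times$. The functors $M\mapsto M_z$ and $M\mapsto M_a$ are monoidal. If $S$ and $S'$ are simple and $S$ is non-trivial, then $S_a\cong S'$ for only finitely many $a$.

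The universal $R$-matrix gives isomorphisms
\[
R^\univ_{M,N}\colon M\ten N_z\longrightarrow N_z\ten M
\]
defined over $\kk(\!(z)\!)$. They are natural in $M$ and $N$, and they satisfy
\begin{equation}\label{eq:hexagon}
\begin{split}
R^\univ_{M\ten M',N}&=(R^\univ_{M,N}\ten1)(1\ten R^\univ_{M',N}),\\
R^\univ_{M,N\ten N'}&=(1\ten R^\univ_{M,N'})(R^\univ_{M,N}\ten1).
\end{split}
\end{equation}
Suppose $M$ and $N$ are simple. There is $c_{M,N}\in\kk(\!(z)\!)^\times$ such that $R^\ren_{M,N}=c_{M,N}R^\univ_{M,N}$ is defined over $\kk[z^{\pm1}]$ and vanishes at no point of $\kk^\times$. Its value at $z=1$ is denoted by $\mathbf r_{M,N}$. In \cite[Section 3]{KKOP20}, one finds a homomorphism $\Deg$ to $\Z$, defined on a subgroup of $\kk(\!(z)\!)^\times$ that contains $\kk(z)^\times$ and all the $c_{M,N}$. On $\kk(z)^\times$, it is twice the order of vanishing at $z=1$. One sets
\[
\Lambda(M,N)=\Deg c_{M,N}\qquad\text{and}\qquad\dd(M,N)=\tfrac12\bigl(\Lambda(M,N)+\Lambda(N,M)\bigr).
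\]

\begin{proposition}[{\cite[Section 3]{KKOP20}}]\label{prop:invariants}
Let $L$, $M$ and $N$ be simple modules.
\begin{enumerate}[(1)]
\item We have $\dd(M,N)\in\Z_{\geq0}$ and $\Lambda(M,N)=\Lambda(N,\DD M)$.
\item Every composition factor $S$ of $M\ten N$ satisfies
\[
\Lambda(L,S)\leq\Lambda(L,M)+\Lambda(L,N)\quad\text{and}\quad\Lambda(S,L)\leq\Lambda(M,L)+\Lambda(N,L).
\]
Both are equalities if $M\ten N$ is simple.
\end{enumerate}
\end{proposition}

\subsection{Real simple modules}

A simple module is \emph{real} if its tensor square is simple. Its duals and its tensor powers are then real as well.

\begin{theorem}[{\cite{KKKO15}, \cite[Sections 3 and 4]{KKOP20}, \cite[Section 2]{KKOP24b}}]\label{thm:real}
Let $M$ and $N$ be simple modules, with $M$ real.
\begin{enumerate}[(1)]
\item The modules $M\ten N$ and $N\ten M$ have simple heads and simple socles. The head of each is isomorphic to the socle of the other.
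\item The module $M\ten N$ is simple if and only if $\dd(M,N)=0$.
\item If $\dd(M,N)>0$, then $\dd(M,S)<\dd(M,N)$ for every composition factor $S$ of $M\ten N$.
\end{enumerate}
\end{theorem}

In case (2), we say that $M$ and $N$ \emph{commute}. By \eqref{eq:adjunction} and (1), the module $N$ is the socle of $\DD M\ten(M\hd N)$. Hence, for real $M$ and simple $N,N'$,
\begin{equation}\label{eq:cancel}
M\hd N\cong M\hd N'\quad\Longrightarrow\quad N\cong N'.
\end{equation}
If $M$ and $M'$ are commuting real modules, then $M\ten M'$ is real, and (1) gives $M\hd(M'\hd N)\cong(M\ten M')\hd N$.

\begin{lemma}[{\cite[Lemma 3.10]{KKKO15}}]\label{lem:KKKO}
Let $M_1,M_2,M_3\in\Cg$, and let $A\subseteq M_1\ten M_2$ and $B\subseteq M_2\ten M_3$ be submodules.
\begin{enumerate}[(1)]
\item If $A\ten M_3\subseteq M_1\ten B$, there is a submodule $K\subseteq M_2$ with $A\subseteq M_1\ten K$ and $K\ten M_3\subseteq B$.
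\item If $M_1\ten B\subseteq A\ten M_3$, there is a submodule $K\subseteq M_2$ with $M_1\ten K\subseteq A$ and $B\subseteq K\ten M_3$.
\end{enumerate}
\end{lemma}

\section{The commutant of a real simple module}\label{sec:commutant}

Fix a real simple module $F$, and define $\ZZ_F^d$ and $\ZZ_F$ as in the introduction. Each $\ZZ_F^d$ is a Serre subcategory of $\Cg$. The category $\ZZ_F$ is closed under subquotients and direct sums, so it is abelian. Both $\one$ and $F$ lie in $\ZZ_F^0$.

\begin{lemma}\label{lem:monoidal}
We have $\ZZ_F^d\ten\ZZ_F^{d'}\subseteq\ZZ_F^{d+d'}$.
\end{lemma}

\begin{proof}
Let $L\in\ZZ_F^d$ and $L'\in\ZZ_F^{d'}$ be simple, and let $S$ be a composition factor of $L\ten L'$. Proposition \ref{prop:invariants} gives $\Lambda(S,F)\leq d+d'$ and $\Lambda(F,S)\leq-d-d'$. Since $\dd(F,S)\geq0$, both are equalities.
\end{proof}

\subsection{Rational \texorpdfstring{$R$}{R}-matrices for arbitrary modules}

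For $X\in\Cg$, write $R_X=R^\univ_{X,F}$. For a simple module $L$, write $c_L=c_{L,F}$ and $R_L^\ren=R^\ren_{L,F}$. When $X$ is not simple, $R_X$ need not be a scalar multiple of a rational map. We get around this as follows.

Let $\lambda\colon\kk(\!(z)\!)\to\kk(z)$ be a $\kk(z)$-linear form. Apply it to the entries of the matrix of $R_X$ in $\kk$-bases of $X$ and $F$. This gives a map
\[
R_X^\lambda\colon X\ten F_z\longrightarrow F_z\ten X
\]
defined over $\kk(z)$. It is $U_q'(\g)$-linear because $U_q'(\g)$ acts through matrices with entries in $\kk[z^{\pm1}]$. It is natural in $X$, and $R_L^\lambda=\lambda(c_L^{-1})R_L^\ren$ for a simple module $L$.

The next lemma is a form of the block decomposition of $\Cg$ (see \cite{KKOP22}). We include a direct proof.

\begin{lemma}\label{lem:rational}
If $0\to L'\to X\to L\to0$ is a non-split exact sequence with $L$ and $L'$ simple, then $c_L/c_{L'}\in\kk(z)$.
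\end{lemma}

\begin{proof}
Suppose not. We can then choose $\lambda$ with $\lambda(c_L^{-1})=1$ and $\lambda(c_{L'}^{-1})=0$. The map $R_X^\lambda$ vanishes on $L'\ten F_z$ and induces a lift $L\ten F_z\to F_z\ten X$ of the isomorphism $R_L^\ren$. Hence $F_z\ten X\to F_z\ten L$ has a section $s$ over $\kk(z)$.

Choose $a\in\kk^\times$ which is not a pole of $s$ and such that $(\DD F\ten F)_a$ and $L\ten\DD X$ have no non-trivial composition factor in common. By \eqref{eq:adjunction}, the specialization $s_a$ corresponds to a morphism
\[
\varphi\colon L\ten\DD X\longrightarrow\DD F_a\ten F_a.
\]
The image of $\varphi$ has only the weight zero, so it is a sum of copies of $\one$. Since $\Hom(\one,\DD F_a\ten F_a)\cong\End(F_a)=\kk$, the morphism $\varphi$ factors through $\coev$. This means that $s_a=1\ten s_0$ for some $s_0\colon L\to X$. Then $s_0$ splits the sequence, a contradiction.
\end{proof}

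\subsection{Cancellation and commutation}

The proof of the following lemma adapts the argument used in \cite{KKKO15} to prove Theorem \ref{thm:real}(1).

\begin{lemma}\label{lem:nonsplit}
Let $0\to L'\to X\to L\to0$ be a non-split exact sequence in $\ZZ_F^d$ with $L$ and $L'$ simple. It remains non-split after applying $-\ten F$ or $F\ten-$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:rational}, $c_L/c_{L'}$ is a rational function. It has neither a zero nor a pole at $z=1$, because $\Lambda(L,F)=\Lambda(L',F)$. Choose $\lambda$ with $\lambda(c_L^{-1})=1$, so that $\lambda(c_{L'}^{-1})=c_L/c_{L'}$. Let $p\geq0$ be the order of the pole of $R_X^\lambda$ at $z=1$, and let
\[
r\colon X\ten F\longrightarrow F\ten X
\]
be the value of $(z-1)^pR_X^\lambda$ at $z=1$. Then $r\neq0$. It induces maps $r'\colon L'\ten F\to F\ten L'$ and $r''\colon L\ten F\to F\ten L$. They are both nonzero if $p=0$ and both zero if $p>0$. Note also that $\mathbf r_{F,F}$ is a nonzero scalar, since $F\ten F$ is simple, and that the only submodules of $X$ are $0$, $L'$ and $X$.

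Suppose that $X\ten F=(L'\ten F)\oplus N$ for a submodule $N$. By naturality and \eqref{eq:hexagon}, the map
\[
c_FR_{X\ten F}=(R_X\ten1)(1\ten R_F^\ren)
\]
sends $N\ten F_z$ into $F_z\ten N$. Apply $\lambda$, multiply by $(z-1)^p$ and set $z=1$. We obtain $r(N)\ten F\subseteq F\ten N$. By Lemma \ref{lem:KKKO}(1), there is $K\subseteq X$ with $r(N)\subseteq F\ten K$ and $K\ten F\subseteq N$. The second inclusion shows that $K$ does not contain $L'$. Thus $K=0$ and $r(N)=0$. It follows that $r''=0$, and hence that $r'=0$. So $r$ vanishes on both summands of $X\ten F$, a contradiction.

Suppose now that $F\ten X=(F\ten L')\oplus N$. The same steps, applied to
\[
c_FR_{F\ten X}=(R_F^\ren\ten1)(1\ten R_X),
\]
give $(1\ten r)(N\ten F)\subseteq F\ten N$. Equivalently, $N\ten F\subseteq F\ten r^{-1}(N)$. By Lemma \ref{lem:KKKO}(1), there is $K\subseteq X$ with $N\subseteq F\ten K$ and $K\ten F\subseteq r^{-1}(N)$. The first inclusion forces $K=X$, so $\im r\subseteq N$. It follows that $r'=0$, and hence that $r''=0$. Therefore $\im r\subseteq N\cap(F\ten L')=0$, again a contradiction.
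\end{proof}

\begin{theorem}\label{thm:commutant}
Let $F$ be a real simple module.
\begin{enumerate}[(1)]
\item The endofunctors $F\ten-$ and $-\ten F$ of $\ZZ_F$ are fully faithful.
\item For $X\in\ZZ_F$, every submodule of $F\ten X$ is of the form $F\ten K$ for a submodule $K\subseteq X$.
\item For $X\in\ZZ_F$, we have $F\ten X\cong X\ten F$.
\end{enumerate}
\end{theorem}

\begin{proof}
The two functors preserve each $\ZZ_F^d$, and there are no nonzero morphisms between these categories for different values of $d$. So we may work inside a single $\ZZ_F^d$.

(1) Let $E$ be either functor. We claim that $E$ is bijective on $\Hom(X,Y)$ and injective on $\Ext^1(X,Y)$ for all $X,Y\in\ZZ_F^d$. For simple $X$ and $Y$, the first assertion follows from Theorem \ref{thm:real}(2) and \eqref{eq:cancel}, and the second is Lemma \ref{lem:nonsplit}. Since $E$ is exact, it is compatible with the six-term exact sequences for $\Hom$ and $\Ext^1$ in each variable. The general case follows from the four lemma by induction on the sum of the lengths of $X$ and $Y$.

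(2) A nonzero submodule $N\subseteq F\ten X$ contains a simple submodule. The latter is isomorphic to $F\ten L$ for a composition factor $L$ of $X$. By (1), its inclusion is $1\ten f$ for some $f\colon L\to X$. We conclude by induction, replacing $X$ with $X/f(L)$.

(3) Choose $\lambda$ such that $\lambda(c_L^{-1})\neq0$ for every composition factor $L$ of $X$. Then $R_X^\lambda$ is invertible, and
\[
\iota=(1\ten(R_X^\lambda)^{-1})(\coev\ten1)\colon X\longrightarrow(\DD F)_z\ten X\ten F_z
\]
is an injective morphism over $\kk(z)$. Let $\mc O$ be the local ring of $\kk[z]$ at $z=1$. Let $\mc L\subseteq\kk(z)\ten X$ be the inverse image under $\iota$ of the lattice $\mc O\ten\DD F\ten X\ten F$. It is a $U_q'(\g)$-stable $\mc O$-lattice, and $\iota$ induces an embedding
\[
j\colon X'=\mc L/(z-1)\mc L\longrightarrow\DD F\ten X\ten F.
\]
By construction, $X'$ lies in the closure of the orbit of $X$ in the variety of $U_q'(\g)$-modules of dimension $\dim X$. In particular, it has the same composition factors as $X$, so $X'\in\ZZ_F^d$.

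Let $f\colon F\ten X'\to X\ten F$ be adjoint to $j$. By (2), its kernel is $F\ten K$ for some $K\subseteq X'$. Naturality of the adjunction gives $j|_K=0$, so $K=0$. Comparing dimensions, we see that $f$ is an isomorphism. By (1), we now have $\dim\End(X')=\dim\End(X)$. The orbits of $X'$ and $X$ therefore have the same dimension. As the first lies in the closure of the second, they coincide, and $X'\cong X$.
\end{proof}

\begin{remark}
The condition on $\Lambda(L,F)$ in the definition of $\ZZ_F$ cannot be dropped. Let $F$ be a two-dimensional simple module in type $\mathsf A_1^{(1)}$, and let $X=F\ten\DD F$. Both composition factors of $X$ commute with $F$, and $\Hom(\one,X)=0$. However, $1\ten\coev$ is a nonzero element of $\Hom(\one\ten F,X\ten F)$.
\end{remark}

\section{Localization and rigidity}\label{sec:localization}

\subsection{The construction}

The isomorphisms of Theorem \ref{thm:commutant}(3) have not been chosen naturally, so we cannot quote the localization procedures of \cite{KKK18,KKOP21}. The following proposition requires no such choice.

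\begin{proposition}\label{prop:localization}
Let $\mathscr A$ be an essentially small $\kk$-linear monoidal category and let $F\in\mathscr A$. Suppose that $F\ten-$ and $-\ten F$ are fully faithful, and that $F\ten X\cong X\ten F$ for all $X\in\mathscr A$. Then $\mathscr A$ is equivalent to a full monoidal subcategory of a $\kk$-linear monoidal category $\widetilde{\mathscr A}$ in which $F$ is invertible and every object is isomorphic to $X\ten F^{-n}$ for some $X\in\mathscr A$ and $n\geq0$.
\end{proposition}

\begin{proof}
We may assume that $\mathscr A$ is small and strict. Let $\mathscr M$ be the $2$-colimit of the sequence of left $\mathscr A$-module categories
\[
\mathscr A\xrightarrow{-\ten F}\mathscr A\xrightarrow{-\ten F}\mathscr A\longrightarrow\cdots.
\]
Its objects are the pairs $(X,n)$ with $X\in\mathscr A$ and $n\geq0$, and
\[
\Hom_{\mathscr M}((X,m),(Y,n))=\varinjlim_p\Hom_{\mathscr A}(X\ten F^{p-m},Y\ten F^{p-n}).
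\]
The action is given by $Z\ten(X,n)=(Z\ten X,n)$. The functor $X\mapsto(X,0)$ is fully faithful, and we identify $\mathscr A$ with its essential image. The action of $F$ on $\mathscr M$ is fully faithful by hypothesis. It is essentially surjective because
\[
(X,n)\cong(X\ten F,n+1)\cong F\ten(X,n+1).
\]

Let $\widetilde{\mathscr A}$ be the category of $\kk$-linear $\mathscr A$-module endofunctors of $\mathscr M$, with product $G\ten H=H\circ G$. Giving a module functor $\mathscr A\to\mathscr M$ amounts to giving its value at $\one$. Hence giving an object $G\in\widetilde{\mathscr A}$ amounts to giving objects $m_n=G(\one,n)$ of $\mathscr M$ together with isomorphisms $m_n\cong F\ten m_{n+1}$, and similarly for morphisms. Since $F$ acts by an equivalence, the evaluation
\[
\widetilde{\mathscr A}\longrightarrow\mathscr M,\qquad G\longmapsto G(\one,0),
\]
is an equivalence of categories.

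The functors $G$ with $G(\one,0)\in\mathscr A$ are exactly those preserving $\mathscr A$. They form a full monoidal subcategory of $\widetilde{\mathscr A}$. Restriction is a monoidal functor from this subcategory to the category of module endofunctors of $\mathscr A$, which is monoidally equivalent to $\mathscr A$. The composite is the evaluation at $\one$, so it is a monoidal equivalence. Under it, $F$ corresponds to the functor $(X,n)\mapsto(X\ten F,n)$. This functor is invertible, with quasi-inverse $(X,n)\mapsto(X,n+1)$. Finally, $X\ten F^{-n}$ evaluates to $(X,n)$, so every object has this form.
\end{proof}

By Lemma \ref{lem:monoidal} and Theorem \ref{thm:commutant}, the proposition applies to $\mathscr A=\ZZ_F$. We denote the resulting category by $\Cg[F^{-1}]$.

\begin{lemma}\label{lem:abelian}
The category $\Cg[F^{-1}]$ is a $\Hom$-finite abelian length category, and its tensor product is exact in each variable. Its simple objects are the $L\ten F^{-n}$ with $L\in\ZZ_F$ simple. Its Grothendieck ring is $K_0(\Cg)[[F]^{-1}]$.
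\end{lemma}

\begin{proof}
The category is the increasing union of the full subcategories $\ZZ_F\ten F^{-n}$. Each of them is equivalent to $\ZZ_F$, and the inclusions identify with $-\ten F$, which is exact and preserves simple objects. This proves the assertions on the abelian structure.

Tensoring with an invertible object is an equivalence, hence exact. For $Y\in\ZZ_F$, we have $F^{-n}\ten Y\cong Y\ten F^{-n}$. It follows that $Y\ten-$ and $-\ten Y$ are exact on each $\ZZ_F\ten F^{-n}$.

The Grothendieck ring is $K_0(\ZZ_F)[[F]^{-1}]$. If $L\in\Cg$ is simple and $n\geq\dd(F,L)$, then all composition factors of $F^n\ten L$ commute with $F$ by Theorem \ref{thm:real}(3). Hence this ring is all of $K_0(\Cg)[[F]^{-1}]$.
\end{proof}

\subsection{Duals}

The next lemma is a known general fact; compare \cite{EP24}. We give a proof for completeness.

\begin{lemma}\label{lem:extension}
Let $\mathscr B$ be an essentially small abelian monoidal length category whose tensor product is exact in each variable. If every simple object has a right dual, then so does every object. The same holds for left duals.
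\end{lemma}

\begin{proof}
By symmetry and induction, it suffices to treat an exact sequence $0\to A\to X\to B\to0$ in which $A$ and $B$ have right duals $A^*$ and $B^*$. The tensor product extends to an exact and cocontinuous product on the Grothendieck category $\operatorname{Ind}\mathscr B$. So, for every $Z\in\mathscr B$, the functor $Z\ten-$ has a right adjoint $H_Z$. The functors $H_A\cong A^*\ten-$ and $H_B\cong B^*\ten-$ are exact. Consider the sequence
\begin{equation}\label{eq:internal}
0\longrightarrow H_B(Y)\longrightarrow H_X(Y)\longrightarrow H_A(Y)\longrightarrow0.
\end{equation}
If $Y$ is injective, it becomes exact under every functor $\Hom(Z,-)$, so it is exact. Taking an injective resolution and using that $R^1H_B=0$, we see that \eqref{eq:internal} is exact for all $Y$.

In particular, $X^*=H_X(\one)$ has finite length, so it lies in $\mathscr B$. The counit $e\colon X\ten X^*\to\one$ induces a morphism $X^*\ten Y\to H_X(Y)$. It is invertible by \eqref{eq:internal} and the five lemma, because the corresponding morphisms for $A$ and $B$ are. Thus $e$ induces bijections
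\[
\Hom(Z,X^*\ten Y)\longrightarrow\Hom(X\ten Z,Y)
\]
for all $Y$ and $Z$, which means that $X^*$ is a right dual of $X$.
\end{proof}

\begin{theorem}\label{thm:rigid}
For every real simple module $F$, the category $\Cg[F^{-1}]$ is rigid. Denote its right duality functor by $\DD_F$. If $L\in\ZZ_F$ is simple, then
\begin{align*}
\DD_FL&\cong(F^n\hd\DD L)\ten F^{-n}&&\text{for }n\geq\dd(F,\DD L),\\
\DD_F^{-1}L&\cong F^{-n}\ten(\DD^{-1}L\hd F^n)&&\text{for }n\geq\dd(F,\DD^{-1}L).
\end{align*}
\end{theorem}

\begin{proof}
Invertible objects have duals. By Lemmas \ref{lem:abelian} and \ref{lem:extension}, it is therefore enough to show that the two objects in the statement are a right and a left dual of $L$.

Let $n\geq\dd(F,\DD L)$. Put $G=F^n$ and $L^\vee=G\hd\DD L$. By Theorem \ref{thm:real}(3), the simple module $L^\vee$ commutes with $F$, so it lies in $\ZZ_F$. By Theorem \ref{thm:real}(1), there are morphisms
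\[
G\ten\DD L\xrightarrow{\ p\ }L^\vee\xrightarrow{\ i\ }\DD L\ten G
\]
in $\Cg$, with $p$ surjective and $i$ injective. By \eqref{eq:adjunction}, they correspond to morphisms
\[
c_0\colon G\longrightarrow L^\vee\ten L\qquad\text{and}\qquad e_0\colon L\ten L^\vee\longrightarrow G.
\]
These two morphisms lie in $\ZZ_F$, even if $\DD L$ does not. The composite
\[
s=(e_0\ten1_L)(1_L\ten c_0)\colon L\ten G\longrightarrow G\ten L
\]
is the image of $ip$ under the bijection
\[
\Hom(G\ten\DD L,\DD L\ten G)\cong\Hom(L\ten G,G\ten L).
\]
So $s$ is a nonzero morphism between simple modules, hence an isomorphism.

We now work in $\Cg[F^{-1}]$. Put $L^*=L^\vee\ten G^{-1}$, and choose an isomorphism $u\colon L\ten G^{-1}\to G^{-1}\ten L$. Using $G\ten G^{-1}\cong\one$, define
\[
e=e_0\ten1_{G^{-1}}\colon L\ten L^*\to\one\quad\text{and}\quad c=(1_{L^\vee}\ten u)(c_0\ten1_{G^{-1}})\colon\one\to L^*\ten L.
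\]
The interchange law gives
\[
(e\ten1_L)(1_L\ten c)=(1_G\ten u)(s\ten1_{G^{-1}}).
\]
This is an automorphism of $L$, hence a nonzero scalar. After rescaling $c$, it is the identity. The other composite $t=(1_{L^*}\ten e)(c\ten1_{L^*})$ is a scalar because $L^*$ is simple. The first identity implies $e(1_L\ten t)=e$. As $e\neq0$, we get $t=1$. Thus $L^*$ is a right dual of $L$.

The argument for the left dual is the mirror image of this one. It starts from the morphisms $\DD^{-1}L\ten G\to\DD^{-1}L\hd G\to G\ten\DD^{-1}L$.
\end{proof}

If both $L$ and $\DD L$ commute with $F$, we can take $n=0$ and obtain $\DD_FL\cong\DD L$.

By Proposition \ref{prop:invariants}(2), we can extend $\Lambda$ to the simple objects of $\Cg[F^{-1}]$ by
\[
\Lambda(L\ten F^{-m},L'\ten F^{-n})=\Lambda(L,L')-m\Lambda(F,L')-n\Lambda(L,F).
\]
The corresponding extension of $\dd$ is $\dd(L\ten F^{-m},L'\ten F^{-n})=\dd(L,L')$.

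\begin{proposition}\label{prop:Lambda}
For all simple objects $L,L'\in\Cg[F^{-1}]$, we have $\Lambda(L,\DD_FL')=\Lambda(L',L)$. Consequently, $\Lambda(\DD_FL,\DD_FL')=\Lambda(L,L')$.
\end{proposition}

\begin{proof}
We may assume that $L,L'\in\ZZ_F$. Put $G=F^n$ with $n$ large, $N=\DD L'$ and $S=G\hd N$. Let $A$ be the kernel of $G\ten N\to S$. By \eqref{eq:hexagon}, the map $c_{L,G}c_{L,N}R^\univ_{L,G\ten N}$ is defined over $\kk[z^{\pm1}]$, and its value at $z=1$ is $(1\ten\mathbf r_{L,N})(\mathbf r_{L,G}\ten1)$. Since $\mathbf r_{L,G}$ is invertible, the image of this value is $G\ten\im\mathbf r_{L,N}$.

This image is not contained in $A\ten L$. Indeed, Lemma \ref{lem:KKKO}(2) would otherwise give a submodule of the simple module $N$ that is neither $0$ nor $N$. Hence the induced map
\[
c_{L,G}c_{L,N}R^\univ_{L,S}=c_{L,G}c_{L,N}c_{L,S}^{-1}R^\ren_{L,S}
\]
is regular and nonzero at $z=1$. It follows that $\Lambda(L,S)=\Lambda(L,G)+\Lambda(L,N)$. By Theorem \ref{thm:rigid} and Proposition \ref{prop:invariants}(1), we get
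\[
\Lambda(L,\DD_FL')=\Lambda(L,\DD L')=\Lambda(L',L).
\]
The second identity follows by applying the first one twice.
\end{proof}

Let $\CC\subseteq\Cg$ be a monoidal Serre subcategory containing $F$. We denote by $\CC[F^{-1}]$ the full subcategory of $\Cg[F^{-1}]$ formed by the objects isomorphic to $X\ten F^{-n}$ with $X\in\CC\cap\ZZ_F$. It is a monoidal Serre subcategory. As in Lemma \ref{lem:abelian}, its Grothendieck ring is $K_0(\CC)[[F]^{-1}]$. Duality functors are exact, so $\CC[F^{-1}]$ is rigid as soon as it contains $\DD_F^{\pm1}L$ for each of its simple objects $L$.

\section{Duality as suspension}\label{sec:suspension}

\subsection{The setting}

Let $\CC\subseteq\Cg$ be a $\Lambda$-monoidal categorification, in the sense of \cite[Section 6]{KKOP20}, of a skew-symmetric cluster algebra $\mc A$ with a finite set of indices $K=K^{\mathrm{un}}\sqcup K^{\mathrm{fr}}$. Thus $\CC$ is a monoidal Serre subcategory with $K_0(\CC)\cong\mc A$. Each seed $t$ consists of an extended exchange matrix $\widetilde B=(b_{ik})$ and of pairwise commuting real simple modules $M_i$, $i\in K$, whose classes are its cluster variables. They satisfy $\sum_j\Lambda(M_i,M_j)b_{jk}=-2\delta_{ik}$.

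For $a\in\N^K$, put $M^a=\bigotimes_iM_i^{a_i}$. Let $b_k$ be the $k$-th column of $\widetilde B$, and let $[-]_+$ denote the componentwise positive part. If $M_k'$ is the module obtained by mutation at $k$, then
\begin{equation}\label{eq:exchange}
M_k\hd M_k'\cong M^{[-b_k]_+}\qquad\text{and}\qquad M_k'\hd M_k\cong M^{[b_k]_+}.
\end{equation}
Every simple object of $\CC$ is a composition factor of a tensor product of cluster variables. By Proposition \ref{prop:invariants}, it therefore commutes with the frozen modules.

Throughout this section, we assume that \emph{the unfrozen part of the quiver of $\mc A$ admits a reddening sequence}. A maximal green sequence is an example of such a sequence.

Fix a seed $t_0$ and a subset $J\subseteq K^{\mathrm{un}}$. The main case is $J=K^{\mathrm{un}}$. From now on, we only mutate at indices in $J$, and we put
\[
F=\bigotimes_{i\in K\setminus J}M_i.
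\]
The modules $M_i$ with $i\notin J$ are invertible in $\CC[F^{-1}]$ and commute with all its simple objects. For simple objects $L$ and $L'$, we write $L\sim L'$ if they differ by a tensor product of these modules and their inverses.

Let $Q$ be the full subquiver on $J$ of the quiver of $t_0$. It has a reddening sequence by \cite{Mul16}. Choose a non-degenerate potential $W$ on $Q$ over $\mathbb C$. We use the following facts on the cluster category $\mc C=\mc C(Q,W)$; see \cite{Ami09,BDP14,CKLP13,Kel12,KD20}.
\begin{enumerate}[(C1)]
\item The pair $(Q,W)$ is Jacobi-finite, and $\mc C$ is $\Hom$-finite and $2$-Calabi--Yau. Each seed $t$ determines a cluster-tilting object $\bigoplus_{i\in J}T_i$, with exchange triangles
\[
T_k\to\bigoplus_{i\in J}T_i^{[-b_{ik}]_+}\to T_k'\to\Sigma T_k\quad\text{and}\quad T_k'\to\bigoplus_{i\in J}T_i^{[b_{ik}]_+}\to T_k\to\Sigma T_k'.
\]
\item The objects $X=\bigoplus_iT_i^{c_i}$, for all seeds and all $c\in\N^J$, are the \emph{reachable rigid} objects. The module $V(X)=M^c$ depends only on $X$.
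\item The class of reachable rigid objects is stable under $\Sigma$ and $\Sigma^{-1}$.
\end{enumerate}
By Cao \cite[Corollary 5.17 and Theorem 6.11]{Cao23} and Plamondon \cite[Proposition 4.15]{Pla11}, we also have
\begin{equation}\label{eq:Cao}
\dd(V(X),V(Y))=\dim\Hom_{\mc C}(X,\Sigma Y)
\end{equation}
for reachable rigid $X$ and $Y$.

\begin{remark}
If $W$ is the restriction of a non-degenerate potential on the whole unfrozen quiver, then $\mc C$ is the Iyama--Yoshino reduction of the larger cluster category at the summands indexed by $K^{\mathrm{un}}\setminus J$; see \cite[Theorem 7.4]{Kel11}.
\end{remark}

\subsection{\texorpdfstring{$g$}{g}-vectors and indices}

The following construction is due to Kashiwara--Kim \cite{KK19} for quiver Hecke algebras. Let $L\in\CC$ be simple and let $t$ be a seed. By the Laurent phenomenon, $[M^a][L]$ is a linear combination of cluster monomials of $t$ when all entries of $a$ are large. Hence $M^a\hd L\cong M^{a'}$ for some $a'\in\N^K$. The vector
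\[
g_t(L)=a'-a\in\Z^K
\]
does not depend on $a$. By \eqref{eq:cancel}, it determines $L$. Moreover,
\begin{equation}\label{eq:shift}
g_t(M^c\hd L)=g_t(L)+c\qquad(c\in\N^K).
\end{equation}

On the additive side, every $X\in\mc C$ fits into a triangle
\[
\bigoplus_iT_i^{a_i}\longrightarrow\bigoplus_iT_i^{a_i'}\longrightarrow X\longrightarrow\bigoplus_i\Sigma T_i^{a_i},
\]
and its \emph{index} is $\ind_t(X)=a'-a\in\Z^J$.

\begin{lemma}\label{lem:index}
For every reachable rigid object $X$ and every seed $t$, the restriction of $g_t(V(X))$ to $J$ is $\ind_t(X)$.
\end{lemma}

\begin{proof}
Let $t'$ be the mutation of $t$ at $k\in J$. For a simple module $L\in\CC$, put $g=g_t(L)$ and $g'=g_{t'}(L)$. We claim that $g_k'=-g_k$ and that, for $i\neq k$,
\begin{equation}\label{eq:mutation}
g_i'=\begin{cases}g_i+[b_{ik}]_+g_k&\text{if }g_k\geq0,\\ g_i+[-b_{ik}]_+g_k&\text{if }g_k\leq0.\end{cases}
\end{equation}
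The right-hand sides in \eqref{eq:exchange} commute with $M_k$ and $M_k'$. Hence, for $p\geq0$,
\[
M_k^p\hd(M_k')^p\cong M^{p[-b_k]_+}\qquad\text{and}\qquad(M_k')^p\hd M_k^p\cong M^{p[b_k]_+}.
\]
Writing $e_k$ for the $k$-th standard basis vector, we get
\[
g_t((M_k')^p)=p([-b_k]_+-e_k)\qquad\text{and}\qquad g_{t'}(M_k^p)=p([b_k]_+-e_k).
\]
Together with \eqref{eq:shift}, this proves the claim when $L$ is a cluster monomial of $t$ or of $t'$. For general $L$, take $c\in\N^K$ with $c_k=0$ and all other entries large. Replacing $L$ by $M^c\hd L$ adds $c$ to both $g$ and $g'$. After this replacement, $g_t(L)$ is the $g_t$-vector of a cluster monomial of $t$ (if $g_k\geq0$) or of $t'$ (if $g_k\leq0$). So $L$ is that cluster monomial, and the claim follows.

By (C1) and the theorem of Dehy--Keller \cite[Theorem 3.1]{DK08}, the index of a rigid object obeys the same rule, with $i$ ranging over $J$. The two vectors in the statement agree in a seed containing $X$, hence in all seeds.
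\end{proof}

\subsection{The comparison}

\begin{theorem}\label{thm:suspension}
The category $\CC[F^{-1}]$ is rigid. For reachable rigid objects $X,Y\in\mc C$ and $n\in\Z$, we have
\[
\DD_F^nV(X)\sim V(\Sigma^nX)\qquad\text{and}\qquad\dd(V(X),\DD_F^nV(Y))=\dim\Hom_{\mc C}(X,\Sigma^{n+1}Y).
\]
\end{theorem}

\begin{proof}
Choose a seed $t$ in which $X=\bigoplus_iT_i^{c_i}$, so that $V(X)=M^c$. The object $\Sigma X$ is reachable by (C3), and its index is $-c$. By Lemma \ref{lem:index}, we have
\[
g_t(V(\Sigma X))=-c+f^+-f^-
\]
for some $f^+,f^-\in\N^K$ supported outside $J$. Put $V'=M^{f^-}\ten V(\Sigma X)$. By \eqref{eq:shift}, we have $g_t(V(X)\hd V')=f^+$, and so
\[
V(X)\hd V'\cong M^{f^+}.
\]
In the rigid category $\Cg[F^{-1}]$, the surjection $V(X)\ten V'\to M^{f^+}$ corresponds to a nonzero morphism $V'\to\DD_FV(X)\ten M^{f^+}$. Its source and target are simple, so it is an isomorphism. This proves $\DD_FV(X)\sim V(\Sigma X)$. Applying this to $\Sigma^{-1}X$ gives $\DD_F^{-1}V(X)\sim V(\Sigma^{-1}X)$, and the first formula follows by iteration. The second one follows from the first and \eqref{eq:Cao}, because $\dd$ depends only on the classes of its arguments modulo $\sim$.

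It remains to prove rigidity. By the first formula, all iterated duals of the modules $M^a$ lie in $\CC[F^{-1}]$. Let $L\in\CC\cap\ZZ_F$ be simple. A surjection $M^a\ten L\to M^{a'}$ corresponds to an embedding
\[
L\longrightarrow\DD_FM^a\ten M^{a'}.
\]
Therefore $\DD_FL$ is a quotient of $\DD_FM^{a'}\ten\DD_F^2M^a$, and $\DD_F^{-1}L$ is a quotient of $\DD_F^{-1}M^{a'}\ten M^a$. Both lie in $\CC[F^{-1}]$.
\end{proof}

\begin{corollary}\label{cor:period}
Suppose that $\Sigma^{2N}T_i\cong T_i$ for all $i\in J$, in some seed. Then $\DD_F^{2N}L\sim L$ for every simple object $L\in\CC[F^{-1}]$.
\end{corollary}

\begin{proof}
The functor $\DD_F^{2N}$ is an exact monoidal autoequivalence, and $\DD_F^{2N}M^a\sim M^a$ for all $a$ by Theorem \ref{thm:suspension}. We may assume that $L\in\CC\cap\ZZ_F$. Applying this functor to a surjection $M^a\ten L\to M^{a'}$, we obtain a surjection $M^a\ten L'\to M^{a'}$ with $L'\sim\DD_F^{2N}L$. For large $p$, the objects $L\ten F^p$ and $L'\ten F^p$ are simple modules, and
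\[
M^a\hd(L\ten F^p)\cong M^{a'}\ten F^p\cong M^a\hd(L'\ten F^p).
\]
By \eqref{eq:cancel}, we get $L\cong L'$.
\end{proof}

Rigidity persists when we invert a further real module, whether or not it is reachable.

\begin{corollary}\label{cor:anyreal}
Let $F_0$ be the tensor product of the frozen modules of $\CC$. Let $R\in\CC$ be any real simple module and put $G=R\ten F_0$. Then $\CC[G^{-1}]$ is rigid.
\end{corollary}

\begin{proof}
The module $G$ is real, since $R$ commutes with $F_0$. Let $L\in\CC\cap\ZZ_G$ be simple. By Theorems \ref{thm:rigid} and \ref{thm:suspension} with $J=K^{\mathrm{un}}$, the module $F_0^n\hd\DD L$ lies in $\CC$ for large $n$. Hence so does
\[
G^n\hd\DD L\cong R^n\hd(F_0^n\hd\DD L).
\]
By Theorem \ref{thm:rigid}, this gives $\DD_GL\in\CC[G^{-1}]$. Left duals are treated in the same way.
\end{proof}

\section{The categories attached to positive braids}\label{sec:braids}

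Let $\g$ be of arbitrary affine type, and let $\Delta$ be the simply-laced Dynkin diagram associated with it in \cite{KKOP22}. Let $\mathbb D=\{L_i\}_{i\in\Delta_0}$ be a complete duality datum and let $\mathsf b=\sigma_{i_1}\cdots\sigma_{i_r}$ be a positive braid of type $\Delta$. The category $\CC=\Cg^{\mathbb D}(\mathsf b)$ is the monoidal Serre subcategory generated by the corresponding affine cuspidal modules $S_1,\dots,S_r$. This family contains the categories $\CC_\ell$. It also contains the categories $\Cg^{[a,b],\mc D,\underline w_0}$ studied in \cite{CCJ26}, for all finite intervals and all complete PBW-pairs.

By \cite{KKOP24a,KKOP25}, $\CC$ is a $\Lambda$-monoidal categorification of the cluster algebra of the word $(i_1,\dots,i_r)$. It has one frozen variable for each letter occurring in the word. The unfrozen part of its quiver has a maximal green sequence by Shen--Weng \cite[Section 4]{SW21}. So Section \ref{sec:suspension} applies. We take $J=K^{\mathrm{un}}$, so that $F$ is the tensor product of the frozen modules. We still have to check that no object of $\CC$ is lost in passing to the commutant.

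\begin{lemma}\label{lem:blocks}
We have $\CC\subseteq\ZZ_F$.
\end{lemma}

\begin{proof}
Call a $\mathbb Q$-valued function $d$ on the simple objects of $\CC$ a \emph{grading} if $d(S)=d(L)+d(L')$ whenever $S$ is a composition factor of $L\ten L'$. Every simple object of $\CC$ commutes with $F$, so $\Lambda(-,F)$ is a grading by Lemma \ref{lem:monoidal}.

Fix a seed $t$. Any grading satisfies $d(L)=\sum_ig_t(L)_i\,d(M_i)$, and the exchange relations give $\sum_ib_{ik}d(M_i)=0$ for all $k\in K^{\mathrm{un}}$. The matrix $\widetilde B$ has full rank, by its compatibility with $\Lambda$. Hence the space of gradings has dimension at most $|K^{\mathrm{fr}}|$.

In \cite{KKOP22}, each simple object $L\in\CC$ is assigned an element $\mathsf E(L)$ of the root lattice of $\Delta$. This assignment is additive on composition factors of tensor products, and $\Ext^1(L,L')=0$ unless $\mathsf E(L)=\mathsf E(L')$. The elements $\alpha_i=\mathsf E(L_i)$ form a system of simple roots, and
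\[
\mathsf E(S_k)=s_{i_1}\cdots s_{i_{k-1}}(\alpha_{i_k});
\]
see \cite{KKOP24b,KKOP25}. As $k$ runs through the first occurrences of the letters, these roots are unitriangular with respect to the simple roots. They therefore span a space of dimension $|K^{\mathrm{fr}}|$.

It follows that every grading, and in particular $\Lambda(-,F)$, is a linear function of $\mathsf E$. So there are no extensions between simple objects of $\CC$ on which $\Lambda(-,F)$ takes different values. Hence every object of $\CC$ is a direct sum of objects of the categories $\ZZ_F^d$.
\end{proof}

\begin{theorem}\label{thm:braids}
The category $\CC=\Cg^{\mathbb D}(\mathsf b)$ is a full monoidal subcategory of $\CC[F^{-1}]$. The latter is rigid, and its Grothendieck ring is the cluster algebra of $\mathsf b$ with invertible coefficients. For reachable rigid objects $X,Y\in\mc C$ and $n\in\Z$, we have
\[
\DD_F^nV(X)\sim V(\Sigma^nX)\qquad\text{and}\qquad\dd(V(X),\DD_F^nV(Y))=\dim\Hom_{\mc C}(X,\Sigma^{n+1}Y).
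\]
\end{theorem}

\begin{proof}
Combine Lemma \ref{lem:blocks} with Theorem \ref{thm:suspension}.
\end{proof}

The suspension functor is periodic for the cluster categories of the $\CC_\ell$. We can now transfer this to all their simple modules. An analogous $6$-periodicity for quiver Hecke algebras of finite type was found in \cite{KKOP21}.

\begin{theorem}\label{thm:periodicity}
Let $\g$ be untwisted of simply-laced type, and let $h$ be the Coxeter number of $\Delta$. Let $\ell\geq1$ and $N=(h+\ell+1)/\gcd(h,\ell+1)$. Then $\DD_F^{2N}L\sim L$ for every simple object $L\in\CC_\ell[F^{-1}]$.
\end{theorem}

\begin{proof}
The unfrozen part of the initial quiver of $\CC_\ell$ is the triangle product of an orientation of $\Delta$ with a quiver of type $\mathsf A_\ell$. Its canonical potential is rigid, hence non-degenerate; see \cite[Section 9]{CCJ26}. For this potential, Keller \cite{Kel13} constructs an autoequivalence $\Phi=\tau\ten1$ of $\mc C$ satisfying
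\[
\Phi^h\cong\Sigma^{-2}\qquad\text{and}\qquad\Phi^{h+\ell+1}\cong\mathrm{id}.
\]
Since $h+\ell+1$ divides $hN$, we get $\Sigma^{2N}\cong\mathrm{id}$. The result follows from Corollary \ref{cor:period}.
\end{proof}

\begin{example}
In type $\mathsf A_1^{(1)}$, the category $\CC_1$ is generated by a two-dimensional module $V$ and by $V'=\DD V$. The frozen module $F$ has dimension three, and there are non-split exact sequences
\[
0\to F\to V\ten V'\to\one\to0\qquad\text{and}\qquad0\to\one\to V'\ten V\to F\to0.
\]
The module $\DD V'$ does not belong to $\CC_1$. In $\CC_1[F^{-1}]$, the two surjections give $\DD_FV\cong V'$ and $\DD_FV'\cong V\ten F^{-1}$. This matches the cluster category of type $\mathsf A_1$, whose two indecomposable objects are exchanged by $\Sigma$.
\end{example}

\end{document}
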